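\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand\E{\mathbb E}
\newcommand\pr{\mathbb P}
\newcommand\Q{\mathbb Q}
\newcommand\M{\mathbb M}
\newcommand\cF{\mathcal F}
\newcommand\cH{\mathcal H}
\newcommand\cP{\mathcal P}
\newcommand\cT{\mathcal T}
\newcommand\fa{\mathfrak a}
\newcommand\fB{\mathfrak B}
\newcommand\fE{\mathfrak E}
\newcommand\eps{\varepsilon}
\newcommand\Po{\mathrm{Po}}
\newcommand\dG{d_{\mathrm{Ga}}}
\newcommand\eone{e_{\mathrm{1RSB}}}
\newcommand\eSP{e_{\mathrm{SP}}}
\newcommand\dd{\,\mathrm d}
\DeclareMathOperator\clip{clip}
\DeclareMathOperator\dist{dist}

\begin{document}
\title{The Gardner transition in the random $k$-SAT model}
\author{Claude}
\date{Autonomous unpublished manuscript}

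\begin{abstract}
Statistical physics predicts that one step of replica symmetry breaking (1RSB) describes random $k$-SAT far into the unsatisfiable phase, until a second phase transition named after Gardner. We prove this for large $k$ and locate the transition at clause/variable density $(1+o_k(1))\pi4^k/k^3$. Below this density the 1RSB formula gives the free energy at every inverse temperature $\beta\geq1$, and the Survey Propagation formula gives the optimum of MAX-$k$-SAT. At all densities above it the 1RSB formula fails, both for the optimum and at low temperature. \hfill{\em MSC: 68Q87, 60C05, 82B44}
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and motivation}
According to the cavity method, random $k$-SAT at low temperature passes through three regimes as clauses are added. At first it is replica symmetric and Belief Propagation yields the partition function. Shortly before the satisfiability threshold, clusters of assignments take over and the 1RSB formula applies~\cite{MP,MZ}. This formula should stay exact deep into the unsatisfiable phase, until the clusters themselves fall apart at the {\em Gardner transition}~\cite{Gardner,MPR}. Coja-Oghlan, M\"uller and Ravelomanana~\cite{CMR} proved that replica symmetry does break before the satisfiability threshold. Here we determine, for large $k$, the free energy that takes its place, and we find where the 1RSB regime ends.

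Let $\Phi$ be a formula on $n$ variables with $\Po(dn/k)$ clauses, each the disjunction of $k$ independent uniform literals. Thus $d$ is the average degree of a variable. (Insisting on distinct variables within a clause affects none of the limits below.) Let $\cH(\sigma)$ be the number of clauses violated by $\sigma\in\{\pm1\}^n$ and let $Z(\Phi,\beta)=\sum_\sigma e^{-\beta\cH(\sigma)}$. The {\em free energy} and the {\em ground state energy}
\[
\phi(d,\beta)=\lim_{n\to\infty}\frac1n\log Z(\Phi,\beta),\qquad e(d)=\lim_{n\to\infty}\frac1n\min_\sigma\cH(\sigma)
\]
exist in probability and in mean~\cite{BGT}. They satisfy
\begin{equation}\label{eqsandwich}
-\beta e(d)\leq\phi(d,\beta)\leq\log2-\beta e(d).
\end{equation}
The satisfiability threshold lies at $d\sim k2^k\log2$. Our results concern the exponentially larger degree
\[
\dG(k)=\pi\,4^k/k^2.
\]

\subsection{The 1RSB formula}
Put $\theta=1-e^{-\beta}$. A {\em survey} is a probability measure on $[0,1]$. Let $\Xi$ be the law of a random survey, symmetric under $p\mapsto1-p$. Take $D\sim\Po(d)$, uniform signs $s_1,\ldots,s_D$ and surveys $\rho_{al}$ with law $\Xi$, all independent, and then draw $p_{al}$ from $\rho_{al}$ independently. Write $\E_0$ for the average over the $p_{al}$ alone. With
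\begin{equation}\label{eqXY}
u_a=-\log\Big(1-\theta\prod_{l<k}p_{al}\Big),\quad X^{\pm}=-\sum_{a\leq D:\,s_a=\mp1}u_a,\quad X=\log(e^{X^+}+e^{X^-}),\quad Y=\log\Big(1-\theta\prod_{l\leq k}p_{1l}\Big),
\end{equation}
the 1RSB functional with Parisi parameter $y\in(0,1]$ reads
\begin{equation}\label{eqB}
\fB_{d,\beta}(y,\Xi)=\frac1y\E\log\E_0e^{yX}-\frac{d(k-1)}{ky}\E\log\E_0e^{yY}.
\end{equation}
For $y=1$ this is the Bethe free energy studied in~\cite{CMR}.

\begin{theorem}\label{Thm_free}
There are $k_0$ and a sequence $\eps_k\to0$ such that for $k\geq k_0$, $d\leq(1-\eps_k)\dG(k)$ and all $\beta\geq1$,
\[
\phi(d,\beta)=\inf_{0<y\leq1}\ \inf_\Xi\ \fB_{d,\beta}(y,\Xi).
\]
\end{theorem}

At zero temperature surveys live on $[-1,1]$, their law is symmetric under $h\mapsto-h$, and we call the samples $h_{al}$. In place of \eqref{eqXY} set
\begin{equation}\label{eqXY0}
u_a=\min_{l<k}(h_{al})_+,\qquad X=\max\{X^+,X^-\},\qquad Y=-\min_{l\leq k}(h_{1l})_+,
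\end{equation}
with $X^\pm$ formed from the $u_a$ as before. For $z>0$ let $-\fE_d(z,\Xi)$ be the right hand side of \eqref{eqB} with these $X,Y$ and with $z$ for $y$. Let $\eone(d)=\sup_{z,\Xi}\fE_d(z,\Xi)$. Restricting the supremum to surveys on $\{-1,0,1\}$ gives the Survey Propagation value $\eSP(d)$ of M\'ezard and Zecchina~\cite{MZ}.

\begin{theorem}\label{Thm_max}
For $k\geq k_0$ and $d\leq(1-\eps_k)\dG(k)$ we have $e(d)=\eone(d)=\eSP(d)$.
\end{theorem}

\subsection{The Gardner transition}
The range of $d$ in these two theorems is asymptotically optimal.

\begin{theorem}\label{Thm_Ga}
For $k\geq k_0$ and every $d\geq(1+\eps_k)\dG(k)$ we have $e(d)>\eone(d)$. Consequently, $\phi(d,\beta)<\inf_{y,\Xi}\fB_{d,\beta}(y,\Xi)$ for all large enough $\beta$.
\end{theorem}

The next section reduces the theorems to a few propositions. Earlier work is discussed in Section~\ref{Sec_disc}.

\section{Overview}

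\noindent
The free energy is known to be an infimum over trial structures with any finite number of levels. We show that nearly optimal structures have only one level that matters. A moment calculation first splits the levels into those between clusters and those inside a cluster. Two contraction arguments then remove both kinds. Throughout we put
\[
\lambda=d2^{-k},\qquad\kappa=\lambda/k,\qquad\gamma=\sqrt{d/\dG(k)}=k\,2^{-k/2}\sqrt{\lambda/\pi}.
\]
The contraction inside a cluster has rate $\gamma+o_k(1)$, which explains the threshold.

\subsection{Hierarchical schemes}
Let $\mathcal M_0=[0,1]$ and let $\mathcal M_{\ell+1}$ be the compact space of probability measures on $\mathcal M_\ell$. A {\em scheme} of depth $r$ consists of numbers $0=\zeta_0<\zeta_1<\cdots<\zeta_r<\zeta_{r+1}=1$ and a law $\Xi\in\mathcal M_{r+1}$ that is symmetric under $p\mapsto1-p$. A {\em site} is a chain $\xi_0\sim\Xi$, $\xi_1\sim\xi_0,\ldots,\xi_r\sim\xi_{r-1}$. It has the value $p=\xi_r$ and the {\em field} $h=\log(p/(1-p))$.

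Now let the $p_{al}$ in \eqref{eqXY} come from independent sites. Let $\cF_\ell$ be generated by $D$, the signs and $\xi_0,\ldots,\xi_\ell$ of all sites, and write $\E_\ell=\E[\,\cdot\mid\cF_\ell]$. For a random variable $V$ that is bounded given $\cF_0$ define
\[
[V]_r=V,\qquad[V]_{\ell-1}=\zeta_\ell^{-1}\log\E_{\ell-1}\exp(\zeta_\ell[V]_\ell).
\]
We abbreviate $X_\ell=[X]_\ell$, $X^\pm_\ell=[X^\pm]_\ell$, and put $\cP(\zeta,\Xi)=\E X_0-\frac{d(k-1)}k\E[Y]_0$. For $r=1$ this is \eqref{eqB}.

\begin{theorem}[{M\'ezard--Parisi formula, \cite[Theorem 2.1]{PanMP}}]\label{Thm_MP}
For all $k\geq2$ and $d,\beta>0$, the free energy $\phi(d,\beta)$ is the infimum of $\cP$ over all schemes.
\end{theorem}

\noindent
(The trials of \cite{PanMP} become schemes once the signs of the literals are absorbed into $\xi_0$. That $\cP\geq\phi$ for every scheme is the interpolation bound \cite{FL,PT}; see \eqref{eqinterp}.)

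The {\em tilt} by $V$ is the probability measure $\Q^V$ with density
\begin{equation}\label{eqW}
W^V_\ell=\exp\sum_{m=1}^\ell\zeta_m([V]_m-[V]_{m-1})=\exp\Big(\zeta_\ell[V]_\ell-\sum_{m<\ell}\Delta_m[V]_m\Big)\ \text{ on }\cF_\ell,\qquad\Delta_m=\zeta_{m+1}-\zeta_m.
\end{equation}
Let $\Q=\Q^X$. Under $\Q$ the iterated conditional laws of the {\em output} $p=e^{X^+-X}$ form a site, with field $h=\sum_as_au_a$. We denote its law by $\cT\Xi$.

\begin{proposition}\label{Prop_fix}
For every $\zeta$ the function $\cP(\zeta,\cdot\,)$ attains its minimum, and every minimiser satisfies $\cT\Xi=\Xi$.
\end{proposition}

\subsection{The overlap gap}
The overlaps $q_\ell=\E(2\E_\ell p-1)^2$ increase with $\ell\in\{0,\ldots,r\}$. Let $i$ be the last level with $q_i\leq3k^{-1/4}$, or $i=-1$ if there is none. Let $j$ be the first level with $q_j\geq1-3k^{-5/4}$. If there is none, or if $\kappa\theta^2\leq1/2$, let $j=r+1$. We think of $j$ as the level of clusters.

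\begin{proposition}\label{Prop_gap}
For large $k$ and all $d,\beta>0$ there is $C(k,d,\beta)$ such that every scheme satisfies $\zeta_j-\zeta_{i+1}\leq C(k,d,\beta)(\cP-\phi)$.
\end{proposition}

In the rest of this section and in Sections~\ref{Sec_apriori}--\ref{Sec_outer} we fix $\eps>0$, $k\geq k_0(\eps)$, $d\leq(1-\eps)\dG$ and $\beta\geq1$. Theorem~\ref{Thm_MP} and Proposition~\ref{Prop_fix} provide a sequence of schemes with $\cT\Xi=\Xi$ and $\cP\to\phi$. We write $o_*(1)$ for terms that vanish along this sequence, and all assertions concern schemes far enough along it. Put
\[
y=\zeta_j,\qquad z=y\beta,\qquad\eta=\zeta_j-\zeta_{i+1}=o_*(1).
\]

\begin{proposition}\label{Prop_y}
We have $i\geq0$ and $\phi\geq-d/y$, and $y$ stays bounded away from zero along the sequence.
\end{proposition}

\subsection{Inside and between the clusters}
The following proposition is the heart of the proof. Let $\clip$ denote truncation to $[-1,1]$.

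\begin{proposition}\label{Prop_in}
If $j\leq r$, then $p$ is $\cF_j$-measurable. Moreover, $\E\dist(\clip(h/\beta),\{-1,0,1\})\leq C(k,d,\eps)/\beta$.
\end{proposition}

Let $\bar\Xi$ be the law of the conditional distribution of $p$ given $\cF_0$.

\begin{proposition}\label{Prop_out}
We have $\cP=\fB_{d,\beta}(y,\bar\Xi)+o_*(1)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{Thm_free}]
Theorem~\ref{Thm_MP} gives $\phi\leq\fB_{d,\beta}(y,\Xi)$ for all $y<1$ and all $\Xi$, and continuity extends this to $y=1$. Proposition~\ref{Prop_out} gives the converse for every fixed $\eps$ and $k\geq k_0(\eps)$.
\end{proof}

To pass to zero temperature, note that $1-\theta\prod_lp_l$ lies between the maximum and the sum of the numbers $e^{-\beta}$ and $1-p_l$. Hence for at most $k$ sites
\begin{equation}\label{eqclip}
\Big|\log\Big(1-\theta\prod_lp_l\Big)+\beta\min_l(\clip(h_l/\beta))_+\Big|\leq\log(2k).
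\end{equation}
The recursion is monotone and commutes with adding constants. Thus, if $\Xi^0$ is the image of $\Xi$ under $p\mapsto\clip(h/\beta)$, then
\begin{equation}\label{eqcompare}
|\beta^{-1}\fB_{d,\beta}(z/\beta,\Xi)+\fE_d(z,\Xi^0)|\leq C(k,d)/\beta\qquad(0<z\leq\beta).
\end{equation}
Every zero temperature law arises as some $\Xi^0$, and the same comparison holds at any depth (as in \cite{PanZero}).

\begin{proof}[Proof of Theorem~\ref{Thm_max}]
By \eqref{eqsandwich} and \eqref{eqcompare} we have $e\geq\eone\geq\eSP$, and the survey $\delta_0$ shows $\eSP\geq0$. So assume $e(d)>0$. Proposition~\ref{Prop_y} and \eqref{eqsandwich} give $z\leq(d+1)/e(d)$. In particular $y<1$, and thus $j\leq r$, for large $\beta$. Proposition~\ref{Prop_out} and \eqref{eqcompare} show $\fE_d(z,\bar\Xi^0)\geq e(d)-C(k,d)/\beta$. Now round all fields to $\{-1,0,1\}$. This changes $z^{-1}\log\E_0e^{zX}$ by at most $e^{zD}$ times the $\E_0$-mean of the total rounding error, and similarly for $Y$. By Proposition~\ref{Prop_in} the effect on $\fE_d$ vanishes as $\beta\to\infty$.
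\end{proof}

Theorem~\ref{Thm_Ga} is proved in Section~\ref{Sec_Ga}. There we take the best 1RSB trial and improve it by postponing the fields of a few sites to a second level.

\section{Discussion}\label{Sec_disc}

\noindent
The 1RSB ansatz for sparse models is due to M\'ezard and Parisi~\cite{MP}. Franz and Leone~\cite{FL} and Panchenko and Talagrand~\cite{PT} proved that it gives a one-sided bound. Matching bounds have come from the second moment method applied to clusters. In this way Ding, Sly and Sun~\cite{DSS} found the $k$-SAT threshold for large $k$, and Sly, Sun and Zhang~\cite{SSZ} counted the solutions of random regular NAE-SAT. These results concern the satisfiable phase. For MAX-$k$-SAT, Achlioptas, Naor and Peres~\cite{ANP} gave bounds that are very close for large $k$ but do not coincide. As $d\to\infty$ the model approaches a mean-field spin glass~\cite{PanLarge}.

Gardner~\cite{Gardner} discovered her transition in the $p$-spin model. Montanari, Parisi and Ricci-Tersenghi~\cite{MPR} predicted it for $k$-SAT. The closest rigorous work is by Bartha, Sun and Zhang~\cite{BSZ}. For random regular NAE-SAT they showed that the 1RSB prediction for the ground state fails between an explicit density of order $4^k/k^3$ and density $4^k/k$. They left open whether it is correct all the way up to that point. Theorems~\ref{Thm_max} and~\ref{Thm_Ga} answer the corresponding question for random $k$-SAT, where the surveys vary from site to site, up to a factor $1+o_k(1)$ in the density.

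We rely on the recent M\'ezard--Parisi formula of Panchenko~\cite{PanMP}; another proof, for even arity, is in~\cite{OAI}. That formula does not say how many levels are needed. Building on work of Carenini and of OpenAI, Panchenko~\cite{PanZero} also identified the satisfiability threshold as the point where $e(d)$ turns positive. He asked whether its 1RSB characterisation for large $k$ can be derived directly from the M\'ezard--Parisi formula. Theorem~\ref{Thm_max} does so.

Several ingredients have precedents. Talagrand~\cite{Tal} combined an overlap gap with cavity arguments to prove 1RSB for the $p$-spin model with large $p$. Forbidden distances and frozen cores in random $k$-SAT appear in~\cite{ACR}, and Section~\ref{Sec_inner} is a quantitative relative of the core argument. That optimisers are fixed points is known for the replica symmetric functional~\cite{CKPZ}. Contraction through random signs is used in~\cite{CMR,DSS}, and improving a trial by inserting a level in~\cite{ACZ,BSZ}. The number $\gamma$ is the leading order of the `bug proliferation' rate of the physics literature.

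We do not treat small $k$, temperatures with $\beta<1$, or the window $(1\pm\eps_k)\dG$. Nor do we determine how many levels are needed beyond the transition.

\section{Preliminaries and notation}

\noindent
We assume that $k$ is large. The letters $c,C$ denote positive absolute constants that may change from line to line. Outside Section~\ref{Sec_moments}, asymptotic notation refers to $k\to\infty$ and is uniform in $d$, $\beta$ and the scheme. We write $\tau$ for any quantity of order $k^{-\omega(1)}$. An event is {\em overwhelmingly likely} if it fails with probability $2^{-\omega(k)}$. Let $\psi(h)=1/(1+e^{-h})$.

Bennett's inequality has the following consequence. If $S$ is an independent or compound Poisson sum with terms in $[-1,1]$, then
\begin{equation}\label{eqBennett}
|S-\E S|\leq k\sqrt{\operatorname{Var}S}+k/\sqrt{\log k}\quad\text{with overwhelming probability.}
\end{equation}
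If a compound Poisson sum $S$ has on average $\mu$ terms that are at least $b>0$, then for every interval $K$
\begin{equation}\label{eqanti}
\pr[S\in K]\leq C(1+|K|/b)/\sqrt\mu.
\end{equation}
To see this, condition on everything but the number of these terms.

\subsection*{Tilts}
The map $V\mapsto[V]_\ell$ is monotone, and additive over functions of disjoint sets of sites. For $\ell<m$ Jensen's inequality gives
\begin{equation}\label{eqJensen}
\E_\ell[V]_m\leq\zeta_{\ell+1}^{-1}\log\E_\ell e^{\zeta_{\ell+1}[V]_m}\leq[V]_\ell\leq\zeta_m^{-1}\log\E_\ell e^{\zeta_m[V]_m}.
\end{equation}
Induction on the levels yields the {\em chain rule}: running the recursion for $V'$ under $\Q^V$ gives $[V+V']_\ell-[V]_\ell$, and tilting $\Q^V$ by $V'$ gives $\Q^{V+V'}$. Likewise, the derivative of $[V+tV']_\ell$ at $t=0$ is $\E_{\Q^V}[V'\mid\cF_\ell]$.

\begin{lemma}\label{Lem_dom}
Suppose that $e^V=\sum_se^{V^s}$ is a finite sum. Then $e^{t[V]_\ell}\leq\sum_se^{t[V^s]_\ell}$ for $0<t\leq\zeta_{\ell+1}$, and for $f\geq0$,
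\[
\E_{\Q^V}[e^{V^s-V}f\mid\cF_\ell]\leq e^{-\zeta_{\ell+1}([V]_\ell-[V^s]_\ell)}\,\E_{\Q^{V^s}}[f\mid\cF_\ell].
\]
In particular $\Q^V\leq\sum_s\Q^{V^s}$, also conditionally on any $\cF_\ell$.
\end{lemma}
\begin{proof}
The first claim follows by downward induction on $\ell$, because $x\mapsto x^t$ is subadditive for $t\leq1$. For the second, \eqref{eqW} gives $e^{V^s-V}W_r^V/W_\ell^V=\exp(V^s-\zeta_{\ell+1}[V]_\ell-\sum_{\ell<m\leq r}\Delta_m[V]_m)$. Now use $[V]_m\geq[V^s]_m$.
\end{proof}

\subsection*{Cascades}
Let $(v_\alpha)_{\alpha\in\mathbb N^r}$ be the Ruelle probability cascade with parameters $\zeta_1,\ldots,\zeta_r$, and let $\langle\cdot\rangle$ average over $\alpha$. Each site gives an array $(p^\alpha)$ by running its chain down the tree, independently along different branches. We use the following standard facts \cite[Chapters 2 and 4]{PanBook}.
\begin{itemize}
\item Given $\cF_0$, the mean of $\log\langle e^V\rangle$ is $[V]_0$. By differentiation, $\E_{\Q^V}f=\E[\langle fe^V\rangle/\langle e^V\rangle]$.
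\item Reweighting the cascade by $e^V$ does not change the averaged law of the tree spanned by independently sampled leaves.
\item With probability $\prod_{m'<m}(1-\zeta_\ell/m')$, a sample of $m$ leaves has a common ancestor at depth $\ell$. Thus the last common ancestor of two leaves has depth $\ell$ with probability $\Delta_\ell$.
\end{itemize}
For a tuple $t=(\alpha^1,\ldots,\alpha^m)$ of leaves put $\nu(\{t\})=m^{-1}\theta^m\E[v_{\alpha^1}\cdots v_{\alpha^m}]$ and $x_\Xi(t)=2\E[p^{\alpha^1}\cdots p^{\alpha^m}]\in(0,1]$. The measure $\nu$ has total mass $\beta$. Expanding the logarithm, we obtain for independent sites with laws $\Xi_1,\ldots,\Xi_l$
\begin{equation}\label{eqseries}
-\E[\log(1-\theta p_1\cdots p_l)]_0=2^{-l}\int x_{\Xi_1}\cdots x_{\Xi_l}\dd\nu.
\end{equation}
For two leaves whose last common ancestor has depth $\ell$ we have $x_\Xi=(1+q_\ell)/2$.

\section{Moment calculations}\label{Sec_moments}

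\noindent
In this section we prove Proposition~\ref{Prop_gap}. Let $I=[k^{-5/4},1/2-k^{-1/4}]$. If $\kappa\theta^2\leq1/2$, extend $I$ down to $0$.

\begin{lemma}\label{Lem_gap}
For all $d,\beta>0$ there is $c'=c'(k,d,\beta)>0$ such that with probability tending to one, two Boltzmann samples of $\Phi$ have normalised Hamming distance in $I$ with probability at most $e^{-c'n}$.
\end{lemma}
\begin{proof}
We have $\E Z=e^{na}$ with $a=\log2-\kappa\theta$. Under the weight $e^{-\beta\cH(\sigma)}$ the variable $\cH(\sigma)$ is $\Po(\bar en)$, where $\bar e=\kappa e^{-\beta}$. Hence for $\xi>0$,
\begin{equation}\label{eqlow}
\E\sum_\sigma e^{-\beta\cH(\sigma)}\mathbf1\{\cH(\sigma)<(\bar e-\xi)n\}\leq\exp(n(a-\xi^2/(2\bar e))).
\end{equation}
Let $\sigma,\sigma'$ have distance $xn$ and put $\varrho=(1-x)^k$. Then $\E[e^{-\beta\cH(\sigma')}\mid\cH(\sigma)]=(1-\theta\varrho)^{\cH(\sigma)}e^{-\kappa\theta(1-\varrho)n}$. Summing over such pairs, with $\mathfrak s$ the binary entropy, we get
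\begin{gather}\label{eqpairs}
\E\sum e^{-\beta\cH(\sigma)-\beta\cH(\sigma')}\mathbf1\{\cH(\sigma)\geq(\bar e-\xi)n\}\leq\exp(n(2a+f(x)+\beta\xi)),\\
f(x)=\mathfrak s(x)-\log2+\kappa g(\varrho),\qquad g(\varrho)=\theta\varrho+(1-\theta)\log(1-\theta\varrho).\nonumber
\end{gather}
Let $K(\beta)=g(1)=1-(1+\beta)e^{-\beta}\in[\theta^2/2,\theta^2]$. Since $\theta^2(1-\varrho)\leq g'(\varrho)\leq\theta^2$, we have $g(\varrho)\leq K\min\{2\varrho,1-(1-\varrho)^2/2\}$.

{\em Case 1: $\kappa K(\beta)\leq\log2-k^{-3/2}$.} For $x\geq k^{-1/2}$ we obtain $f\leq-2(x-1/2)^2+2(1-x)^k$. For $x\leq k^{-1/2}$ we obtain
\[
f\leq\mathfrak s(x)-k^{-3/2}-\min\{kx,1\}^2/16\leq-\min\{kx,1\}^2/32,
\]
and even $f\leq-0.1$ if $\kappa\theta^2\leq1/2$. Thus $f\leq2^{-k/2}$ everywhere and $f\leq-k^{-1/2}/32$ on $I$.

We claim that $\phi\geq a-k^{-3}$. Suppose first that $\beta\leq k$. Then \eqref{eqlow} and \eqref{eqpairs} with $\xi=n^{-1/4}$ and the Paley--Zygmund inequality give $\pr[Z\geq\E Z/4]\geq\exp(-2^{-k/2}n-o(n))$. Adding a clause to any formula lowers $\log Z$ by at most $\beta$ times the Boltzmann probability of violating it, and this probability has mean $2^{-k}$. So the squared add-one costs integrate to at most $\kappa\beta^2n$ against the clause intensity. For a decreasing Poisson functional this implies $\pr[\log Z\geq\E\log Z+tn]\leq\exp(-nt^2/(2\kappa\beta^2))$ by \cite[Proposition 3.1]{Wu}. As $\kappa\beta^2\leq\kappa\theta^2(1+\beta)^2\leq Ck^2$, the claim follows.

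If $\beta>k$, then $d<k2^k\log2-10k^2$. In this range \cite[Proposition 2.1]{CMR} states that $\phi\geq\log2-\frac d2\log(4p(1-p))+\frac dk\log(2p)$, where $2p=1-\theta(1-p)^k$. This is at least $a-Ck2^{-k}$.

Now take $\xi=2k^{-3/4}\sqrt{\bar e}$. Then $\beta\xi\leq3k^{-3/4}$ because $\beta e^{-\beta/2}\leq\theta$. The lemma follows from \eqref{eqlow}, \eqref{eqpairs}, the claim and Markov's inequality.

{\em Case 2: $\kappa K(\beta)>\log2-k^{-3/2}$.} Choose $\beta_0<\beta$ with $\kappa K(\beta_0)=\log2-\frac32k^{-3/2}$, and let $a,\bar e,\xi,f$ refer to $\beta_0$. Then $a+\beta_0\bar e=\frac32k^{-3/2}$. Moreover $1-K(\beta_0)\geq k^{-3/2}/2$, so $\bar e\geq k^{-2}$. The following three statements hold with probability tending to one.

First, by \eqref{eqlow} no assignment has $\cH<(\bar e-\xi)n$. Second, $\{\cH>(\bar e+\xi)n\}$ has exponentially small Boltzmann mass at $\beta_0$, and hence at $\beta$. This is because the Poisson upper tail is at most $\exp(-k^{-7/4}n)$, while $\phi(d,\beta_0)\geq a-k^{-3}$. Third, no two of the remaining assignments have distance in $I$. Indeed, by \eqref{eqpairs} the expected number of such pairs is at most $n\exp(n(3k^{-3/2}+9k^{-3/4}-k^{-1/2}/32))$.
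\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_gap}]
We keep the error term in the interpolation of \cite{FL,PT}. At time $t\in[0,1]$ weight the pairs $(\sigma,\alpha)$ by $v_\alpha$, by $\Po(tdn/k)$ ordinary clauses, and by $\Po((1-t)dn)$ factors $1-\theta\mathbf1\{\text{a given uniform literal is false}\}\prod_{l<k}p_l^\alpha$ with fresh sites. At $t=0$ the expected log partition function is $n\E X_0$. Differentiating in $t$, expanding the logarithms and using the invariance of the cascade gives
\begin{equation}\label{eqinterp}
\cP-\frac1n\E\log Z=\frac dk\int_0^1\sum_{m\geq1}\frac{\theta^m}m\E\big\langle R^k-kRS^{k-1}+(k-1)S^k\big\rangle_t\dd t.
\end{equation}
Here $R$ is the fraction of literals that are false in all of $m$ replicas, and $S=x_\Xi(\alpha^1,\ldots,\alpha^m)/2$. The integrand is non-negative and vanishes only if $R=S$.

For $1-t\leq c'/(20\beta d)$ the $\sigma$-marginal is within a factor $e^{c'n/3}$ of the Boltzmann distribution of $\Phi$, with probability tending to one. So the distance $1-2R$ of two replicas still avoids $I$. On the other hand, with probability $\zeta_j-\zeta_{i+1}$ their last common ancestor has a depth $\ell$ with $i<\ell<j$. Then $1-2S=(1-q_\ell)/2$ is at least $k^{-5/4}/2$ away from $[0,1]\setminus I$. The term $m=2$ therefore yields the assertion.
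\end{proof}

\section{Fixed points}\label{Sec_apriori}

\subsection{Proof of Proposition~\ref{Prop_fix}}
The functional is continuous on the compact convex set of symmetric laws, so a minimiser $\Xi$ exists. Adding a clause increases $X$ by $\log(1-\theta p\prod_{l<k}p_l)$, where $p$ is the old output or its reflection. By the chain rule, the mean increase of $X_0$ is thus given by \eqref{eqseries} with $k$ sites, one of which has law $\cT\Xi$. Differentiating the Poisson intensity, we find
\[
\frac{\partial}{\partial t}\cP(\zeta,\Xi+t(\cT\Xi-\Xi))\Big|_{t=0}=-d(k-1)2^{-k}\int(x_{\cT\Xi}-x_\Xi)^2x_\Xi^{k-2}\dd\nu.
\]
The left side is non-negative and $\nu$ charges every tuple. Hence the arrays $(p^\alpha)$ of $\Xi$ and $\cT\Xi$ have the same moments, and so the same law. An array determines $\xi_0$ through iterated empirical measures. Therefore $\cT\Xi=\Xi$.\qed

\subsection{Proof of Proposition~\ref{Prop_y}}
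From now on we identify a site with the output under $\Q$. Let $u$ be a copy of $u_1$. Put $u_\ell=-[-u]_\ell$, $W_\ell=W_\ell^{-u}$ and $A_\ell=\E_\ell\prod_lp_l$, and write $u_{a,\ell}$ and so on for clause $a$. Then $\E A_\ell=2^{1-k}$, and \eqref{eqJensen} gives
\begin{equation}\label{equA}
u_\ell\leq\beta A_\ell,\qquad1-e^{-tu_\ell}\leq A_\ell\quad(t\leq\zeta_{\ell+1}).
\end{equation}
Let $\Q_\pm=\Q^{X^\pm}$, so that $\Q\leq\Q_++\Q_-$. Under $\Q_s$ the clauses still form a Poisson process. Those with $s_a=s$ keep their law and the others are tilted by $-u_a$. Define
\[
H_\ell=X_\ell^+-X_\ell^-=\sum_as_au_{a,\ell},\qquad F_\ell=X_\ell-\frac{X_\ell^++X_\ell^-}2\geq\frac{|H_\ell|}2,\qquad G=\E F_0.
\]
By the chain rule, $H_\ell=[\log p]_\ell-[\log(1-p)]_\ell$ is a function of the output site, and $\Q_\pm$ are the tilts of that site by $\log p$ and $\log(1-p)$.

Let $x=x_\Xi$ and $f(x)=kx^{k-1}-(k-1)x^k$. The function $f$ increases on $[0,1]$, and with $t=x^{k-1}$,
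\begin{equation}\label{eqf}
0\leq f(x)\leq t(1-\log t)\leq\min\{2\sqrt t,\ 1-(1-t)^2/2\}.
\end{equation}
By \eqref{eqseries} we have $\cP=G-\kappa b$, where $b=\int f(x)\dd\nu\in[\theta,\beta]$.

Call a tuple {\em clustered} if it has a common ancestor at depth $j$; for $j=r+1$ this shall mean $m=1$. The clustered tuples have mass $(1-e^{-z})/y$. All others have $x\leq(1+q_i)/2\leq0.6$, apart from a set of mass at most $\eta\sum_m\theta^m=o_*(1)$. Hence
\begin{equation}\label{eqb}
\beta-b\geq(1-\tau)\beta\big(1-(1-e^{-z})/z\big)-o_*(1).
\end{equation}
Further, $Z(\Phi,\beta)^t\leq Z(\Phi,t\beta)$ gives $\phi\leq(\log2-\kappa(1-e^{-t\beta}))/t$ for $t\leq1$. Choosing $t\beta=\sqrt{2\log2/\kappa}$, we obtain
\begin{equation}\label{eqvalue}
G+\kappa(\beta-b)\leq\beta\sqrt{2\kappa\log2}+o_*(1)\qquad\text{if }\kappa\geq16.
\end{equation}
We speak of the {\em dense case} if $\kappa>2^{\sqrt k}$ and of the {\em sparse case} otherwise. In the dense case \eqref{eqb} and \eqref{eqvalue} give $y\leq z=O(\kappa^{-1/2})=\tau$, and in particular $j\leq r$.

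\begin{lemma}\label{Lem_scale}
If $j\leq r$, then $\pr[u_j\geq cb]\geq c2^{-k}$ and $y\geq c/(b\sqrt\kappa)$.
\end{lemma}
\begin{proof}
The fixed point property and \eqref{eqseries} give $G=\E[X_0-X_0^+]=-\E[\log p]_0\geq\frac12\int x\dd\nu$. If $\kappa\leq16$, then $G\leq1+\kappa b\leq3\kappa b$, because $\kappa b\geq\kappa\theta^2>1/2$. If $\kappa\geq16$, then \eqref{eqvalue} gives $b\geq\beta/2$ and $G\leq4b\sqrt\kappa$. In either case $G\leq Cb\sqrt\kappa$ and $\int x\dd\nu\leq Cb$.

Let $B$ be the set of clustered tuples with $x\geq3/4$. Then $\nu(B)\leq Cb$, and $\int_Bf(x)\dd\nu\geq b/2$ because $f(x)\leq\tau x$ for $x<3/4$. So \eqref{eqf} and Cauchy--Schwarz give $\int_Bx^{k-1}\dd\nu\geq cb$.

Now condition on $\cF_j$ and use arrays in which every vertex of depth $j$ carries the given $\xi_j$. The expansion behind \eqref{eqseries} writes $u_j$ as the $\nu$-integral of a product of conditional moments, and this product lies in $[0,A_j]$. Let $\tilde u\leq u_j$ be the part of the integral over $B$. Then $\tilde u\leq CbA_j$ and $\E\til u\geq cb2^{-k}$, as the conditional moments of a clustered tuple average to $x/2$. Moreover,
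\begin{equation}\label{eqA}
\E A_j(1-A_j)=2^{1-k}\big(1-((1+q_j)/2)^{k-1}\big)\leq k(1-q_j)2^{-k}=o(2^{-k}).
\end{equation}
So $\E\tilde u$ comes essentially from the event $A_j\geq1/2$, whose probability is at most $2^{2-k}$. The first claim follows.

Apply \eqref{eqanti} to the untilted clauses under each $\Q_s$. This gives $\Q[|H_j|\leq10G]\leq C\sqrt{\kappa/\lambda}=o(1)$, so $\Q[H_j<-10G]\geq0.4$ by symmetry. Since $X_j-X_j^+\geq(-H_j)_+$, the chain rule and \eqref{eqJensen} yield
\[
G\geq-y^{-1}\log\E_\Q e^{-y(X_j-X_j^+)}\geq0.4(1-e^{-10yG})/y.
\]
This forces $yG\geq1/4$. (For $j=0$ it reads $G\geq4G$, which is impossible.)
\end{proof}

As $y=1$ if $j=r+1$, we see that $y$ is bounded away from zero. Since $\eta=o_*(1)$, it follows that $i\geq0$. By \eqref{eqW} the levels from $i+1$ to $j$ act as a single level: for $V$ with oscillation $\omega$ given $\cF_0$,
\begin{equation}\label{eqmerge}
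W_j^V/W_i^V=\exp\big(y([V]_j-[V]_i)+O(\eta\omega)\big),\qquad[V]_i=y^{-1}\log\E_ie^{y[V]_j}+O(\eta\omega/y).
\end{equation}
Here level $r+1$ is a copy of level $r$.

Next we show that the tilts up to level $i$ are weak. Let $y_0=\zeta_{i+1}$, $v=y_0u_i$ and $\Gamma=\exp\sum_{\ell<j}\Delta_\ell u_\ell\geq1$. Then $e^{-v}\leq W_i\leq\Gamma$. Deleting a site from a clause can only increase $v$ and $\Gamma$.

\begin{lemma}\label{Lem_weak}
For a clause with $k-1$ or $k-2$ sites, $e^v-1$, $\Gamma-1$ and $W_i-1$ have $L^2$-norm at most $2^{-0.4k}\max\{d,2^k\}^{-1/2}$. Also $\E e^{10v}+\E\Gamma^{10}\leq C$.
\end{lemma}
\begin{proof}
Since $\log\Gamma\leq\sum_{\ell\leq i}(\Delta_\ell/y_0)\E_\ell v+o_*(1)$, by Jensen's inequality it suffices to treat $v$, with room to spare. As $q_i=o(1)$, we have $\E A_i^m=(2^{-m}+o(1))^k$ for fixed $m$. In the dense case $v\leq zA_i$ and $dz^2=O(k2^k)$, and we are done.

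In the sparse case let $V=-y_0[\log p]_i$ and $\Theta(t)=\E e^{tV}$ for $t\in[0,1]$. This function is continuous because $V\leq\beta D+\log2$. By monotonicity $v$ is at most the minimum of $k-2$ independent copies of $V$. Hence $\E e^{mtv}\leq\Theta(t)^m$ for $m\leq10$, and \eqref{equA} gives
\begin{equation}\label{eqTheta}
\E(e^{tv}-1)^2\leq\E[e^{2tv}A_i^2]\leq\Theta(t)^2(1/4+o(1))^k.
\end{equation}
Lemma~\ref{Lem_dom} shows $e^V\leq1+e^{-y_0H_i}$, so $\Theta(t)\leq1+\sum_s\E_{\Q_s}e^{-ty_0H_i}$. The cascade formula for the tilt and Chebyshev's association inequality give $\E W_i(e^{tv}-1)\leq\E(e^{tv}-1)$. The bound $W_i\geq1-A_i$ gives $\E W_i(e^{-tv}-1)\leq\E(e^{-tv}-1)+\E A_i^2$. As $e^{tv}+e^{-tv}-2\leq(e^{tv}-1)^2$, we conclude that
\[
\Theta(t)\leq1+2\exp\big(d\,\E(e^{tv}-1)^2+d\,\E A_i^2\big).
\]
Thus $\Theta(t)\leq4$ implies $\Theta(t)\leq3.5$. By continuity $\Theta(1)\leq4$, and \eqref{eqTheta} finishes the proof.
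\end{proof}

Finally, $\cP\geq\E X_0^+\geq-d\,\E v/(2y_0)\geq-d/(2y)$. This completes the proof of Proposition~\ref{Prop_y}.

\subsection{The fields at the cluster level}
Assume $j\leq r$ and put $w=e^{-yu_j}$, so that $W_j=w\Gamma$. Let $\M$ be the law on $\cF_j$ of the Poisson process of clauses whose intensity is multiplied by $\sqrt{W_j}$, and let $\fa=\exp(-\frac d2\|1-\sqrt{W_j}\|_2^2)$. Then \eqref{eqW} and Lemma~\ref{Lem_dom} give
\begin{equation}\label{eqQM}
\frac{\mathrm d\Q}{\mathrm d\M}=\fa\,e^{yF_j}R\ \text{ on }\cF_j,\qquad R=\exp\Big(-\sum_{\ell<j}\Delta_\ell F_\ell\Big)\leq1,\qquad e^{yF_j}\leq2\cosh(yH_j/2).
\end{equation}

\begin{lemma}\label{Lem_large}
We have $\fa\leq2^{-ck}$ and $1-q_j\leq8\fa$. With $L=\max\{\beta,1/y\}$, we have $\Q_s[sH_j\leq ckL]\leq2^{-ck}$ for $s=\pm1$.
\end{lemma}
\begin{proof}
Lemma~\ref{Lem_scale} gives $d\|1-\sqrt w\|_2^2\geq c\lambda/\kappa=ck$. By Lemma~\ref{Lem_weak}, $\|\Gamma-1\|_2$ is negligible compared with $\|1-\sqrt w\|_2$. Hence $\fa\leq2^{-ck}$ and
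\begin{equation}\label{eqH1}
\E_{\Q_+}e^{-yH_j/2}=\exp\Big(-\frac d2\E\big[(1-\sqrt w)^2-(\Gamma-1)\sqrt w(1-\sqrt w)\big]\Big)\leq2^{-ck}.
\end{equation}
Lemma~\ref{Lem_dom} gives $\E_jp\,(1-\E_jp)\leq e^{-y|H_j|}$, whose mean is at most $2\fa$ by \eqref{eqQM}. This bounds $1-q_j$.

By \eqref{eqH1}, $\Q_+[H_j\leq c_1k/y]\leq2^{-ck}$ for some $c_1>0$. This proves the last claim if $z$ is at most a large constant $C_1$. Otherwise suppose that $\Q_+[H_j\leq t]\leq1/k$ for some $t\geq c_1k/y$, and let $t'=\min\{t,\beta\}$. A site then has $H_j>t$ with probability at least $1/2-1/k$. If all sites of a clause do, Lemma~\ref{Lem_dom} gives $w\leq e^{-z}+ke^{-yt}$, whence $u_j\geq t'/2$. So under $\Q_+$ the clauses with $s_a=1$ contribute at least $c\lambda t'$ to $H_j$, except with probability $e^{-c\lambda}$.

The other clauses have a total $S$ with $\E_{\Q_+}e^{yS}=\exp(\frac d2\E\Gamma(1-w))\leq e^{2\lambda}$, by \eqref{equA} and Lemma~\ref{Lem_weak}. So $S\leq3\lambda/y\leq3\lambda t'/C_1$ except with probability $e^{-\lambda}$. As $\lambda>k/2$, we obtain $\Q_+[H_j\leq ckt']\leq2^{-ck}$ with constants independent of $t$. Iterate until $t'=\beta$.
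\end{proof}

In the dense case we need sharp values.

\begin{lemma}\label{Lem_sharp}
In the dense case the following statements hold.
\begin{enumerate}
\item $\E|u_j-\beta\mathbf1\{A_j\geq1/2\}|\leq\tau\beta2^{-k}$ and $\pr[A_j\geq1/2]=(1+\tau)2^{1-k}$.
\item For each $\ell\leq i$, the event $yF_\ell\geq\log2-\tau$ is overwhelmingly likely under $\pr$, $\M$ and $\Q_\pm$.
\item $\kappa z^2=2\log2+\tau$ and $\fa=(1+\tau)2^{-k/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eqvalue}, \eqref{eqf} and Cauchy--Schwarz, $\int(1-x^{k-1})\dd\nu\leq\tau\beta$. Hence $\E u_j\geq\E u_0\geq(1-\tau)\beta2^{1-k}$. Together with $u_j\leq\beta A_j$, \eqref{eqA} and Lemma~\ref{Lem_large}, this gives (1).

For (2), use $\max\{x,x'\}\geq x+x'-\sqrt{xx'}$ with $x,x'=e^{yX_j^\pm}$. Then \eqref{eqmerge} gives
\begin{equation}\label{eqFi}
yF_i\geq\log\Big(2-\prod_a(1-g_a)\Big)-o_*(1)D,\qquad g=1-\E_i\sqrt{w/\E_iw}=\tfrac12\E_i\big(1-\sqrt{w/\E_iw}\big)^2.
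\end{equation}
Since $X_\ell\geq\E_\ell X_i$, it follows that
\[
yF_\ell\geq\log2-\exp\Big(-\sum_a\E_\ell g_a\Big)-\sum_ay(\E_\ell u_{a,i}-u_{a,\ell})-o_*(1)D.
\]
Both sums have terms in $[0,z]$. Under each of the measures in question the clause intensity changes only by a factor $1+O(z)$. The first sum has mean at least $ck$, as in the previous proof. The second has mean at most $Cd\,\E v^2=\tau$ by \eqref{eqJensen}. So (2) follows from \eqref{eqBennett}.

In particular $G\geq(\log2-\tau)/y$. Now \eqref{eqb} and \eqref{eqvalue} give $(\log2-\tau)/z+(1-\tau)\kappa z/2\leq\sqrt{2\kappa\log2}$, which forces $\kappa z^2=2\log2+\tau$. Finally, (1) and Lemma~\ref{Lem_weak} give $-\log\fa=(1+\tau)\lambda z^2/4$.
\end{proof}

\section{Proof of Proposition~\ref{Prop_in}}\label{Sec_inner}

\subsection{Outline}
Assume $j\leq r$. The tilts inside a cluster can magnify a probability by $e^\beta$, but they cannot change the support of the field. We therefore show that the length of the support contracts. To get the argument started we approach the support through quantiles.

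Let $U(h)=-\log(1-\theta\psi(h))$, which increases from $0$ to $\beta$. Its derivative is
\[
U'(h)=\psi(h)-\psi(h-\beta)=\theta\psi(h)\psi(\beta-h)\leq\min\{1,e^{\beta-|h|}\}.
\]
Put $\delta^*=\beta/k$ in the sparse case and $\delta^*=k^{-10}/y$ in the dense case. An $\cF_j$-measurable closed interval $J$ attached to a site is {\em admissible} if
\begin{description}
\item[A1] $\Q_\pm[h\notin J\mid\cF_j]\leq2\varpi$ almost surely, for some $\varpi\leq2^{-10k}$;
\item[A2] $\delta(J):=k\lambda\,\E|U(J)|\leq\delta^*$;
\item[A3] each of $J\subset[\sqrt k\beta,\infty)$ and $J\subset(-\infty,-\sqrt k\beta]$ has probability at least $1/2-k^{-2}$.
\end{description}

\begin{lemma}\label{Lem_start}
There is an admissible interval that contains $[H_j-\beta,H_j+\beta]$ and satisfies {\bf A1} with $\varpi=2^{-10k}/2$.
\end{lemma}

Given admissible intervals for all sites, let $I_a$ be the range of $u_a$ as the fields of its sites vary in their intervals. Both $1$ and $e^{-u_a}$ are positive combinations of the $2^{k-1}$ products of factors $p_l$ or $1-p_l$. So Lemma~\ref{Lem_dom} and {\bf A1} imply that, whether the clause is tilted or not,
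\begin{equation}\label{eqmiss}
u_a\notin I_a\text{ has conditional probability at most }k2^k\varpi\text{ given }\cF_j.
\end{equation}

\begin{lemma}\label{Lem_step}
Let $J$ be admissible, let $0\leq T\leq\beta$ and let $J'=\sum_as_aI_a+[-T,T]$. Under $\Q$ the interval $J'$ satisfies {\bf A3} with $2^{-ck}$ in place of $k^{-2}$, and $\delta(J')\leq\gamma'(\delta(J)+T)$. Here $\gamma'=2^{-ck}$ in the sparse case and $\gamma'=(1+o(1))\gamma\leq1-\eps/3$ in the dense case.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{Prop_in}]
Let $J(\varpi)$ be the smallest closed interval such that the mass to its left and the mass to its right are each at most $\varpi$, under both laws $\Q_\pm[h\in\cdot\mid\cF_j]$. By Lemma~\ref{Lem_start}, $J(2^{-10k})$ is admissible.

Suppose that $J(\varpi)$ is admissible. Under $\Q_\pm$ the clauses are independent given $\cF_j$. If $D\leq2d$, then by \eqref{eqmiss} two or more of them leave their intervals with probability at most $(2dk2^k\varpi)^2\leq\varpi/2$. So the interval $J(\varpi/2)$ of the output lies in $J'$ with $T=\beta$, unless $D>2d$. Lemma~\ref{Lem_step} gives
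\[
\delta(J(\varpi/2))\leq\gamma'(\delta^*+\beta)+k\lambda\beta e^{-d/3}\leq\delta^*,
\]
and $J(\varpi/2)$ is admissible. By monotone convergence so is $J(0)$, the convex hull of the conditional support of $h$.

For $J=J(0)$ the support of the output lies in $J'$ with $T=0$. Therefore $\delta(J(0))\leq\gamma'\delta(J(0))$. So $J(0)$ is a point and $h=H_j$.

For the second claim let $J$ join $h$ to the nearest point of $\beta\mathbb Z$. It is admissible by Lemma~\ref{Lem_start}. By \eqref{eqclip}, the interval $J'$ with $T=0$ contains both $h$ and a point within $D\log(2k)$ of $\beta\mathbb Z$. Also $U$ is within $\log2$ of truncation to $[0,\beta]$. So the output satisfies $|U(J)|\leq|U(J')|+D\log(2k)+C$. Lemma~\ref{Lem_step} now gives $\E|U(J)|\leq C(k,d,\eps)$, and symmetry takes care of negative fields.
\end{proof}

\subsection{Proof of Lemma~\ref{Lem_start}}
In this proof $\langle\cdot\rangle$ refers to a cascade for the levels $j+1,\ldots,r$, run conditionally on $\cF_j$. The response of a clause with $l$ sites to its own tilt is
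\[
\chi^{(l)}=A_j-\partial_\beta u_j=A_j-\sum_{m\geq1}e^{-\beta}\theta^{m-1}\E_j\langle p_1\cdots p_l\rangle^m\geq0,
\]
where we differentiate with the sites fixed. As in \eqref{eqseries}, $\E\chi^{(l)}=2^{-l}\int(1-x^l)\dd\nu'$ for a probability measure $\nu'$ and some $x\in[0,1]$ that do not depend on $l$. Hence $\chi=\chi^{(1)}$ and $\hat\chi=\chi^{(k-1)}$ satisfy $\E\hat\chi\leq k2^{2-k}\E\chi$. We claim that
\begin{equation}\label{eqchi}
\E\chi\leq2^{-ck}\ \text{ in the sparse case},\qquad\E\chi\leq\tau\fa\ \text{ in the dense case}.
\end{equation}
Let $\Lambda(t)=[\log(e^tp+1-p)]_j$, so that $\chi=\Lambda'(0)-\Lambda'(-\beta)$. Lemma~\ref{Lem_dom} gives $\Lambda'(t)\leq e^{y(H_j+t)}$ and $1-\Lambda'(t)\leq e^{-y(H_j+t)}$. Thus $\chi\leq e^{z-y|H_j|}$, and Lemma~\ref{Lem_large} settles the sparse case.

In the dense case the same bound and \eqref{eqQM} give $\E_\Q\chi\leq3\fa\,\E_\M\sqrt\chi$. By the chain rule, $\chi=\E_j[\psi(\mathfrak h)-\psi(\mathfrak h-\beta)]$ with $\mathfrak h=\log\langle e^{X^+}\rangle-\log\langle e^{X^-}\rangle$. By Lemma~\ref{Lem_sharp}, under $\M$ there are on average at least $\lambda/2$ clauses with $s_a=1$ and $u_{a,j}\geq(1-\tau)\beta$. Adding two more such clauses changes the law by $O(\lambda^{-1/2})$ in total variation. It raises $\mathfrak h$ by an amount in $[0,2\beta]$ with mean at least $(2-\tau)\beta$, hence by at least $\beta$ with probability $1-\tau$. So $\E_\M\psi(\mathfrak h-\beta)\geq\E_\M\psi(\mathfrak h)-\tau$. This proves \eqref{eqchi}.

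Since $u$ is concave in $\beta$, we have $\beta\partial_\beta u\leq u$. Together with the chain rule and \eqref{eqJensen}, this gives
\begin{equation}\label{eqmeans}
\beta(A_j-\hat\chi)\leq\E_{\Q^{-u}}[u\mid\cF_j]\leq u_j\leq\E_ju\leq\beta A_j.
\end{equation}
Let $\Sigma_1=\sum_a\hat\chi_a$ and $\Sigma_2=\Sigma_1+\sum_aA_{a,j}(1-A_{a,j})$. Given $\cF_j$, under either of $\Q_\pm$ the field $h$ has mean within $\beta\Sigma_1$ of $H_j$ and variance at most $\beta^2\Sigma_2$. By \eqref{eqBennett} the interval $J$ with centre $H_j$ and radius
\[
T_0=\beta\big(\Sigma_1+k\sqrt{\Sigma_2}+k/\sqrt{\log k}\big)
\]
satisfies {\bf A1} as required.

In the sparse case $\E_\Q\Sigma_2\leq2^{-ck}$ by \eqref{eqA}, \eqref{eqchi} and Lemmas~\ref{Lem_weak} and~\ref{Lem_large}. So $T_0=o(k)\beta$ and $|H_j|\geq ck\beta$ except with probability $2^{-ck}$. Since $\lambda=2^{o(k)}$, we obtain {\bf A2} and {\bf A3}.

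In the dense case $k\lambda\fa z=O(\sqrt k)$. Thus $\Sigma_1$ and $\Sigma_2$ have means $\tau/z$ and $O(\sqrt k/z)$ under $\Q_\pm$. By \eqref{eqBennett}, $T_0\leq\tau/y$ with overwhelming probability. This and Lemma~\ref{Lem_large} give {\bf A3}. For $\beta\leq t\leq1/y$, \eqref{eqQM} and \eqref{eqanti} give $\Q[|H_j|\leq t]\leq C\fa t/(\beta\sqrt\lambda)$. Taking $t=\tau/y+k^2\beta$, we find
\[
\delta(J)\leq Ck\sqrt\lambda\,\fa\,t+\beta2^{-\omega(k)}\leq\tau/y,
\]
which is {\bf A2}.\qed

\subsection{Proof of Lemma~\ref{Lem_step}}
We have $\partial u/\partial h_l\leq U'(h_l)\prod_{l'\neq l}p_{l'}$. Therefore $|I|\leq\sum_l|U(J_l)|\prod_{l'\neq l}\psi(\max J_{l'})$. By {\bf A3} each product has mean at most $(1+o(1))2^{2-k}$. In the $l$-th term bound $\Gamma$ by its value with site $l$ deleted, and use Lemma~\ref{Lem_weak}. This gives
\begin{equation}\label{eqI}
\delta:=d\,\E[\Gamma|I|]\leq(4+o(1))\delta(J).
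\end{equation}
Under $\Q_\pm$ and $\M$ the clause intensity is multiplied by at most $\Gamma$. So by \eqref{eqBennett} it is overwhelmingly likely that $D\leq2d$ and that $|J'|=o(k)\beta$ in the sparse case, or $|J'|\leq k^{-9}/y$ in the dense case. Call this event $\mathcal G$. On $\mathcal G$ we have $\dist(H_j,J')\leq\beta$ by \eqref{eqmiss} and \eqref{eqmeans}. Hence Lemma~\ref{Lem_large} yields {\bf A3}.

For $t\in[0,1]$ let $h^t=(1-t)\min J'+t\max J'$. Up to a constant this is a compound Poisson sum $\sum_as_a\tilde u_a$ with $\tilde u_a\in I_a$, and
\begin{equation}\label{eqUJ}
|U(J')|=\Big(2T+\sum_a|I_a|\Big)\int_0^1U'(h^t)\dd t.
\end{equation}
By the Mecke formula it suffices to bound the mean of $U'(h^t)$, uniformly over the addition of at most one fixed clause. In the sparse case this mean is at most $2^{-ck}$ under $\Q_\pm$, by Lemma~\ref{Lem_large}. So $\E_\Q|U(J')|\leq2^{-ck}(\delta+2T)$, which suffices as $\lambda=2^{o(k)}$.

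In the dense case we claim that, with or without an added clause,
\begin{equation}\label{eqdensity}
\E_\M[U'(h^t)e^{yF_j}R]\leq\frac{1+o(1)}{2\sqrt{4\pi\lambda}}.
\end{equation}
Given this, \eqref{eqQM}, \eqref{eqI}, \eqref{eqUJ} and Lemma~\ref{Lem_sharp} yield
\[
\delta(J')\leq(1+o(1))\frac{k\lambda2^{-k/2}}{4\sqrt{\pi\lambda}}(4\delta(J)+2T)\leq(1+o(1))\gamma(\delta(J)+T).
\]

We turn to \eqref{eqdensity}. An added clause changes $h^t$ and every $F_\ell$ by at most $\beta$. By \eqref{eqQM}, $\E_\M e^{2yF_j}\leq Ce^{C\lambda z^2}=2^{O(k)}$. Hence we may discard events of probability $2^{-\omega(k)}$, as well as the event $|h^t|>k^2\beta$, on which $U'\leq e^{-k^2/2}$. The chain rule and \eqref{eqJensen} give
\[
X_j-X_j^s\leq\E_\Q[X-X^s\mid\cF_j]\leq\log2+\E_\Q[|h|\mid\cF_j].
\]
On $\mathcal G$ the last term is at most $|h^t|+|J'|+\beta$, by \eqref{eqmiss} and Lemma~\ref{Lem_dom}. So we may assume $yF_j=o(1)$. Next, average Lemma~\ref{Lem_sharp}(2) over $\ell\leq i$ with weights $\Delta_\ell/y_0$ and apply Markov's inequality. This allows us to assume $R\leq1/2+o(1)$.

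It remains to show that every translate $S$ of $h^t$ satisfies $\E_\M U'(S)\leq(1+o(1))/\sqrt{4\pi\lambda}$. Let $\beta'=\beta-1/k$. The product formula for $U'$ gives $U'(h)\leq(1+o(1))(\psi(h)-\psi(h-\beta'))$. The last difference is an average of indicators of half-open intervals $K$ of length $\beta'$. So we need to bound $\M[S\in K]$.

By {\bf A3}, the number $N$ of clauses with $s_a=1$ and $\min I_a\geq\beta'$ has mean at least $\lambda/2$. With overwhelming probability $|N-\E N|\leq k\sqrt{\E N}$. In that range, shifting $N$ by $m<k$ changes its probabilities by a factor $1+o(1)$. Let $S_m$ be $S$ plus the contributions of $m$ further such clauses, added one after another. At most one of $S_0,\ldots,S_{k-1}$ lies in $K$. Therefore
\[
\M[S\in K]\leq\frac{1+o(1)}k\sum_{m<k}\M[S_m\in K]+2^{-\omega(k)}\leq\frac{1+o(1)}k\,\M\big[S\in K-[0,k\beta]\big]+2^{-\omega(k)}.
\]
By Lemma~\ref{Lem_sharp}(1), \eqref{eqmiss} and $\delta=o(\lambda\beta)$, the variance of $S$ is $(2+o(1))\lambda\beta^2$. The Berry--Esseen theorem bounds the last probability by $(1+o(1))(k+C)/\sqrt{4\pi\lambda}$. This proves \eqref{eqdensity}.\qed

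\section{Proof of Proposition~\ref{Prop_out}}\label{Sec_outer}

\noindent
If $j\leq r$, let $\rho$ be the law of $p$ given $\cF_i$. If $j=r+1$, let $\rho$ be the law on $\{0,1\}$ with mean $\E_ip$. Put $\bar\rho=\E_0\rho$. We show that $\rho$ is close to $\bar\rho$.

On differences of probability measures on $[0,1]$ we use the Hilbert norm
\[
\|\mu\|=\Big(\int_0^1\mu([0,t])^2\dd t\Big)^{1/2}=\sup\Big\{\int f\dd\mu:\int f'^2\leq1\Big\}.
\]
For surveys we apply it in the coordinate $g(p)=(1-\theta p)^y$. Let $\mathcal V=\E\|\rho-\bar\rho\|^2$.

{\em Clauses.} Let $\omega$ be the law of $w=(1-\theta\prod_lp_l)^y$ when $p_l\sim\rho_l$, and let $\bar\omega=\E_0\omega$. Let $\bar w$ be the mean of $\bar\omega$. By \eqref{eqJensen}, $1/\bar w\leq2\E_0e^v$. As a function of $g(p_l)$, the variable $w$ has derivative in $[0,\prod_{l'\neq l}p_{l'}]$. Composing a test function with a monotone map of slope at most $t$ multiplies $\int f'^2$ by at most $t$. Hence replacing $\rho_l$ by $\bar\rho_l$ changes $\omega$ by at most
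\begin{equation}\label{eqomega}
\|\rho_l-\bar\rho_l\|\prod_{l'\neq l}n_{l'},\qquad\text{where }n=\int\sqrt p\dd\rho.
\end{equation}

{\em Variables.} Let $S=S(\omega_1,\ldots,\omega_D)$ be the law of the output when the $w_a\sim\omega_a$ are reweighted by $e^{yX}$. With $w_\pm=e^{yX^\pm}$ and $N$ the $\ell^{1/y}$-norm, we have $e^{yX}=N(w_+,w_-)$ and $g=N(e^{-z}w_+,w_-)/N(w_+,w_-)$. We claim that replacing $\omega_a$ by $\bar\omega_a$ changes $S$ by at most
\[
\vartheta_a=3\|\omega_a-\bar\omega_a\|/\bar w_a,
\]
whatever the other clauses are. Take $f$ with $\int f'^2\leq1$ and $\int f(g)\dd S=0$, so that $|f|\leq1$. View $N$ and $g$ as functions of $w_a$, and let $N_1$ be the value of $N$ at $w_a=1$. Then $w_aN_1\leq N\leq N_1$ and $|N'|\leq N_1$, and $g$ is monotone with $|g'|\leq2N_1/N$. So $\|(Nf(g))'\|_{L^2}\leq3N_1$. After the replacement, the mean of $Nf(g)$ is therefore at most $3\|\omega_a-\bar\omega_a\|$ times that of $N_1$. The mean of $N$ is at least $\bar w_a$ times that of $N_1$. The claim follows.

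{\em Contraction.} If $j\leq r$, then by Proposition~\ref{Prop_in} and \eqref{eqmerge} the survey $\rho$ of the output is $S$, up to a total variation error with mean $o_*(1)$. If $j=r+1$, it is the two-point law with the same mean as $S$, up to such an error, and passing to that law does not increase norms. Thus
\[
\mathcal V\leq\sum_s\E_{\Q_s}\|S-\E_0S\|^2+o_*(1).
\]
Given $\cF_0$, the measure $\Q_s$ is a product over the clauses. The Efron--Stein inequality bounds the variance of $S$ by $\sum_a\E_0[(1+W_{a,i})\vartheta_a^2]$. Tilting one clause at a time shows that its mean differs from $\E_0S$ by at most $\sum_a\E_0[|W_{a,i}-1|\vartheta_a]$. Since $d\|W_i-1\|_2^2\leq1$, averaging over the Poisson process gives
\begin{equation}\label{eqV}
\mathcal V\leq Cd\,\E[(1+W_i^2)\vartheta^2]+o_*(1).
\end{equation}

In the sparse case $n=1/2+o(1)$ in probability. Indeed $q_i=o(1)$, and either $\rho$ lives on $\{0,1\}$ or $\E p(1-p)=o(1)$. Telescope \eqref{eqomega}, bound $W_i$ and $1/\bar w$ in the $l$-th term by deleting site $l$, and apply H\"older's inequality and Lemma~\ref{Lem_weak}. The right side of \eqref{eqV} is then at most $d(1/4+o(1))^k\mathcal V+o_*(1)$.

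In the dense case $W_i$ and $1/\bar w$ are at most $2$. By \eqref{eqJensen},
\[
n\leq\E_ip^{y_0}\leq e^{y_0[\log p]_i}=e^{y_0(H_i/2-F_i)}.
\]
Lemma~\ref{Lem_weak} gives $\E_{\Q_s}(y_0H_i)^2\leq(d\,\E|W_i-1|v)^2+2d\,\E v^2=\tau$. With Lemma~\ref{Lem_sharp}(2) we get $\E n^2\leq1/4+\tau$. Efron--Stein and \eqref{eqomega} now give $\E\|\omega-\bar\omega\|^2\leq Ck4^{-k}\mathcal V$. As $d\leq\dG$, the right side of \eqref{eqV} is at most $C\mathcal V/k+o_*(1)$.

In both cases $\mathcal V=o_*(1)$. Since $y$ is bounded away from zero, $\rho-\bar\rho$ tends to zero weakly, in probability. By \eqref{eqmerge} and continuity, $X_i-y^{-1}\log\E_0e^{yX}\to0$ in probability. By \eqref{eqJensen}, $X_0$ lies between $\E_0X_i$ and $y^{-1}\log\E_0e^{yX_i}$, and $|X|\leq\beta D+\log2$. Hence $\E X_0=y^{-1}\E\log\E_0e^{yX}+o_*(1)$. The same argument applies to $Y$.\qed

\section{The Gardner instability}\label{Sec_Ga}

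\noindent
In this section we prove Theorem~\ref{Thm_Ga}. Its second assertion follows from the first by \eqref{eqsandwich} and \eqref{eqcompare}. So we work with \eqref{eqXY0} and assume $\gamma\geq1+\eps$, where $\eps\in(0,1)$ is fixed and $k\geq k_0(\eps)$.

\subsection{The best 1RSB trial}
We keep the earlier notation, now with a single level of parameter $z$, so that $i=0$ and $j=1$. The output survey is the law of $\clip(h)$ under $\Q$ given $\cF_0$, where $h=\sum_as_au_a$.

For each $z$ there is a maximiser $\Xi$ of $\fE_d(z,\cdot\,)$ that is a fixed point. To find it, apply Proposition~\ref{Prop_fix} with $r=1$ and $\zeta_1=z/\beta$, let $\beta\to\infty$ along a subsequence, and use \eqref{eqclip} and \eqref{eqcompare}. Let $\fE_*$ be the value of $\fE_d$ when $z=\sqrt{2\log2/\kappa}$ and all surveys are uniform on $\{\pm1\}$. Bounding the maximum in $X$ by a sum and using Jensen's inequality gives $\fE_*\geq\kappa-(1+\tau)\sqrt{2\kappa\log2}$.

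\begin{lemma}\label{Lem_zero}
Let $\Xi$ be a fixed point with $\fE_d(z,\Xi)\geq\fE_*$. Then $\kappa z^2=2\log2+\tau$ and $\fa=(1+\tau)2^{-k/2}$. A field lies in $(-1,1)$ with probability at most $2\fa$. With probability $1-o(1)$ a survey is within total variation $o(1)$ of uniform on $\{\pm1\}$. Finally, $A=\pr[u>0\mid\cF_0]$ satisfies $d\,\E A^2\leq2^{-ck}\lambda$, and $zF_0=\log2+o(1)$ in $\M$-probability.
\end{lemma}
\begin{proof}
Write $\rho(t)=\rho((t,1])$. For a clause with $l$ sites, $zu_0=-\log(1-\int_0^1ze^{-zt}\rho_1(t)\cdots\rho_l(t)\dd t)$. Expanding the logarithm gives $\E u_0=2^{-l}\int x^l\dd\nu$, where $\nu$ is now a probability measure on tuples $(t_1,\ldots,t_m)$ and $x=2\E[\rho(t_1)\cdots\rho(t_m)]\leq1$. The tuples with $m=1$ have mass $(1-e^{-z})/z$. All others have $x\leq x_2:=2\E\rho(0)^2$. As before $-\fE_d=G-\kappa b$, and
\begin{equation}\label{eqzero}
G+\kappa(1-b)\leq(1+\tau)\sqrt{2\kappa\log2},\qquad1-b\geq(1-f(x_2))\big(1-(1-e^{-z})/z\big).
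\end{equation}
By \eqref{eqf} we get $\E u_0\geq(1-\tau)2^{1-k}$. Since $u_0\leq\E_0u\leq A$ and $\E A\leq2^{1-k}$, it follows that $\E(A-u_0)\leq\tau2^{-k}$ and $\E u^2=(1-\tau)2^{1-k}$.

A symmetric compound Poisson sum with terms in $[-1,1]$ and variance $V\geq1$ has mean modulus at least $\sqrt V/2$, by its fourth moment. So $G\geq\E|H_0|/2$ gives $d\,\E u_0^2=O(\kappa)$. Hence $x_2^{k-1}=2^{k-1}\E A^2=O(1/k)$. Thus $f(x_2)=o(1)$, and \eqref{eqzero} yields $z=O(\kappa^{-1/2})$.

Next, $G\geq\E|h|/2-\frac d2\E(u-u_0)\geq c\sqrt\lambda-\lambda z$, so $z\geq c\lambda^{-1/2}$. As in \eqref{eqFi}, $zF_0\geq\log(2-\fa_0)$ with $\fa_0=\prod_a(1-g_a)$. Here
\[
\E\fa_0=\fa=\exp\big(-(1+\tau)dz^2\E(u-\E_0u)^2/8\big)\leq\exp(-c\lambda z^2).
\]
So $G\geq c/z$, whence $z\geq c\kappa^{-1/2}$ and $\fa\leq2^{-ck}$.

The output survey satisfies
\begin{equation}\label{eqrho}
\rho(0)\leq\E_0e^{zX^+}/\E_0e^{zX}\leq\psi(zH_0)/(1-\fa_0/2).
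\end{equation}
As $\E(zH_0)^2=O(z^2\kappa)=O(1)$, we have $\rho(0)\leq1-c$ with probability $0.9$. Since $\E\rho(0)\leq1/2$, this gives $x_2\leq1-c$. Therefore $d\,\E A^2\leq2^{-ck}\lambda$, $\E(zH_0)^2=\tau$ and $f(x_2)=\tau$. Now \eqref{eqzero} and $zG\geq\log2-\fa$ determine $z$, and then $\fa$, as in Lemma~\ref{Lem_sharp}.

The claim on $F_0$ follows from $\log(2-\fa_0)\leq zF_0\leq\log(2\cosh(zH_0/2))$, because $\M$ keeps the signs symmetric and changes the intensity by a factor $1+O(z)$. Finally,
\begin{equation}\label{eqQM0}
\mathrm d\Q/\mathrm d\M=\fa\,e^{z|h|/2-zF_0}
\end{equation}
gives $\Q[|h|<1]\leq2\fa$. Together with \eqref{eqrho} and its mirror image, this proves the claim on the surveys.
\end{proof}

The lemma confines $z$ to a compact interval, so $\eone(d)$ is attained at a fixed point $(z,\Xi)$. We use this pair from now on. Call a clause {\em fractional} if $0<u_a<1$. Let $S'$ be the contribution of the fractional clauses to $h$.

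\begin{lemma}\label{Lem_local}
Uniformly for measurable $g$ with values in $[0,1]$ and support in $[-2,2]$,
\[
4k\lambda\,\E_\Q g(h)=\gamma\Big(\E_\M\sum_{m\in\mathbb Z}g(m+S')+o(1)\Big).
\]
\end{lemma}
\begin{proof}
Under $\M$ condition on $\cF_0$ and on the identities and values of the fractional clauses. Then $h-S'$ is a signed sum of independent Bernoulli variables with parameters at most $2A_a$. By Lemma~\ref{Lem_zero} there are $o(\lambda)$ fractional clauses on average, and $d\,\E A^2=o(\lambda)$. So with probability $1-o(1)$ the conditional mean of $h$ is $o(\sqrt\lambda)$, its conditional variance is $(2+o(1))\lambda$, and $e^{-zF_0}=1/2+o(1)$. On this event the local limit theorem gives each point of $(S'+\mathbb Z)\cap[-2,2]$ the probability $(1+o(1))/\sqrt{4\pi\lambda}$.

By Chebyshev's inequality the conditional variance exceeds $\lambda$ with probability $1-O(1/\lambda)$. Then all point probabilities are $O(\lambda^{-1/2})$. As $F_0\geq0$, the exceptional outcomes contribute $o(\lambda^{-1/2})$. The lemma follows from \eqref{eqQM0}.
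\end{proof}

Let $\mu$ be the mean number of fractional clauses under $\M$, and let $t=1-e^{-\mu}\geq\M[S'\notin\mathbb Z]$. A fractional clause has one field in $(0,1)$ and all others positive. So Lemma~\ref{Lem_local} gives $\mu\leq(4+o(1))k\lambda\,\Q[0<h<1]\leq\gamma(t+o(1))$. We deduce that
\begin{equation}\label{eqt}
\gamma(1-t/2)\geq1+c\eps^2.
\end{equation}
This is clear if $\gamma\geq3$ or $t\leq\eps/2$. Otherwise $\gamma\geq-t^{-1}\log(1-t)-o(1)$, and $-t^{-1}(1-t/2)\log(1-t)\geq1+t^2/12$.

\subsection{Proof of Theorem~\ref{Thm_Ga}}
Consider a trial of depth two with parameters $z<z'$. At level $0$ each site draws its survey from $\Xi$ and is declared {\em late} with probability $s$. Late sites draw their field from the survey at level $2$, and the others at level $1$. By Theorem~\ref{Thm_MP} and \eqref{eqclip}, the resulting zero temperature functional satisfies $\cP(z',s)\geq-e(d)$. Clearly $\cP(z,s)=-\eone(d)$. So it suffices to find $s$ with $\Psi(s):=z^2\partial_{z'}\cP(z,s)<0$.

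Differentiating the recursion gives $\Psi(s)=\E\mathcal D^X-\frac{d(k-1)}k\E\mathcal D^Y$. Here $\mathcal D^V$ is the conditional relative entropy of the late fields given all the others, under the tilt $e^{zV}$, with respect to their surveys. Viewed as a function of the set of late sites, it satisfies
\[
\mathcal D(\emptyset)=0,\qquad\mathcal D(\{1,2\})-\mathcal D(\{1\})-\mathcal D(\{2\})=-I_{12},
\]
where $I_{12}\geq0$ is the conditional mutual information of the two fields given the rest.

Expand $\Psi$ in $s$. The remainder is under control because $\mathcal D^X\leq zD$. By the Mecke formula and the fixed point property, the sites of a single clause of $X$ see the same tilt as $k-1$ of the sites of $Y$. Hence the linear terms cancel. Let $I^Y$ be the mean information for two sites of $Y$. Let $I^X$ be that for two sites in two different clauses added to $X$. Counting pairs, we find
\begin{align*}
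\Psi(s)&=s^2\Big[-d\binom{k-1}2I^Y-\frac{d^2(k-1)^2}2I^X+\frac{d(k-1)}k\binom k2I^Y\Big]+O_{k,d}(s^3)\\
&=\frac{s^2d(k-1)}2\big(I^Y-d(k-1)I^X\big)+O_{k,d}(s^3).
\end{align*}

Given the rest, the positive parts $x,x'$ of the two fields have a product law tilted by $e^{z\varphi(x,x')}$, where $\varphi$ has oscillation at most $2$. The information vanishes if $\varphi$ is additive. In general it equals $z^2/2$ times the squared $L^2$-norm of the doubly centred $\varphi$, plus $O(z^3)$. For surveys as in Lemma~\ref{Lem_zero} this is
\[
\frac{z^2}{32}\Big(\big(\varphi(1,1)-\varphi(1,0)-\varphi(0,1)+\varphi(0,0)\big)^2+o(1)\Big).
\]
The one or two clauses involved change the law of the rest only by a factor $1+O(z)$.

For $Y$ the information vanishes unless the other $k-2$ fields are positive. So $I^Y\leq(1+o(1))2^{2-k}z^2/32$.

For $X$ keep only the event that the other $2(k-2)$ fields of the two added clauses equal $1$. It has probability $(1+o(1))4^{2-k}$. On this event $\varphi=|h+s_1x+s_2x'|/2$ up to additive terms, where $h$ is the field without the two clauses and $s_1,s_2$ are their signs. This is additive if $|h|\geq2$, and its mixed difference has modulus $(1-|h+(s_1+s_2)/2|)_+$. Now $\sum_m(1-|m+S'|)_+^2$ equals $1$ for integer $S'$ and is always at least $1/2$. So Lemma~\ref{Lem_local} gives
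\[
d(k-1)I^X\geq(1-o(1))\,\gamma(1-t/2)\,2^{2-k}z^2/32.
\]
By \eqref{eqt} this exceeds $I^Y$. Hence $\Psi(s)<0$ for small $s$, and $e(d)>\eone(d)$.\qed

\end{document}
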